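\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\OO}{\mathcal O}
\newcommand{\G}{\mathcal G}
\newcommand{\K}{\mathcal K}
\newcommand{\W}{\mathcal W}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fc}{\mathfrak c}
\newcommand{\Cyl}{\mathrm{Cyl}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\def\<{\langle}
\def\>{\rangle}

\title{Hessian estimates and essential self-adjointness for Ornstein--Uhlenbeck operators on loop spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Ornstein--Uhlenbeck operators on the pinned loop space and on the free loop space of a compact Riemannian manifold are essentially self-adjoint on smooth cylindrical functions. They remain so when a non-negative square integrable potential is added. No condition on the curvature or the topology is needed.

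We replace a loop by a broken geodesic with $k$ pieces. The resulting error is $k^{-1/2}$ times a weighted Hessian, and the Gaussian form of the heat kernel bounds this Hessian by $k^{1/2}$.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $M$ be a compact connected smooth Riemannian manifold of dimension $n$, without boundary, and let $p_t$ be the heat kernel of $\frac12\Delta$. We consider two loop spaces $\Omega$ over $M$: the pinned loop space with the Brownian bridge measure, and the free loop space with the measure of H{\o}egh-Krohn and Bismut. In either case the measure is called $\mu$. A vector field $Z$ along a loop has the norm
\begin{equation}\label{Hnorm}
|Z|_H^2=\int_0^1\Big(\Big|\frac{DZ_t}{dt}\Big|^2+\lambda^2|Z_t|^2\Big)dt,
\end{equation}
where $D/dt$ is defined by the stochastic parallel translation of the Levi-Civita connection. Let $\Cyl$ be the space of smooth functions of finitely many positions $x_{r_1},\dots,x_{r_m}$ of the loop, and $\nabla^H$ the gradient for (\ref{Hnorm}). The Ornstein--Uhlenbeck operator $L$ is defined on $\Cyl$ by
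\begin{equation}\label{defL}
\int\Phi\,LF\,d\mu=-\int\<\nabla^H\Phi,\nabla^HF\>_H\,d\mu,\qquad \Phi\in\Cyl .
\end{equation}
These Dirichlet forms and their diffusions were constructed by Driver and R\"ockner \cite{DR92} and, for free loops, by Albeverio, L\'eandre and R\"ockner \cite{ALR93}. The construction selects one self-adjoint extension of $L$, that of Friedrichs. We ask whether there is any other. The answer decides whether the differential expression for $L$ determines its spectrum and the Schr\"odinger evolution on $\Omega$.

For Gaussian measures the Hermite expansion gives uniqueness. There are related results of Acosta \cite{Aco94} for directional operators on group-valued paths, and of Aida \cite{Aid93,Aid95} for submanifolds of Wiener space and loop groups. These rely on an underlying Gaussian calculus. The various notions of uniqueness are compared in Eberle's book \cite{Ebe99}. For the Levi-Civita gradient, Elworthy and Li \cite{EL06,EL07} posed the uniqueness question as a basic open problem, already for path spaces and for the weaker notion of Markov uniqueness. We know of no published result on essential self-adjointness for this gradient on the loop space of a general curved manifold.

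The difficulty is that the coefficients of $L$ involve the stochastic parallel translation, which is not a cylindrical function. Moreover the bracket of two vector fields of finite $H$-norm need not have finite $H$-norm \cite{CM96,EL06}, and this obstructs the usual Bochner argument. On path space the adapted calculus gives some substitutes \cite{CF97}, but they do not survive conditioning on the end point.

Two steps of our argument resemble X.-M.~Li's treatment of Hessians \cite{Li16}. There a second derivative is computed by differentiating the parallel translation, which produces a stochastic integral of the curvature, and then taking a conditional expectation. The heat kernel is measured against its Gaussian ansatz, corrected by Ruse's invariant, so that only a remainder needs to be estimated. We make similar computations on each of the $k$ short bridges into which a partition cuts a loop.

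Let $\bar L$ be the finite dimensional operator obtained by using parallel translation along geodesics between the nodes of the partition. Outside a set of very small measure we show that
\begin{equation}\label{idea1}
\E\big[(LF-\bar LF)^2\mid\text{nodes}\big]\lesssim k^{-1}\sigma(F)^2+\|\operatorname{grad}F\|^2,
\end{equation}
where $\sigma(F)$ is a weighted Hilbert--Schmidt norm of the Hessian of $F$. For the solution of $F-\bar LF=f$, with $f$ a fixed cylindrical function, we show that
\begin{equation}\label{idea2}
\E\,\sigma(F)^2\lesssim k .
\end{equation}
The two powers of $k$ cancel. The error is therefore bounded in $L^2$, and it tends to zero weakly, which is enough. There is no room to lose even a logarithm, and this is the reason for the weights in $\sigma$.

Proving uniqueness through estimates on finite dimensional resolvents is a known strategy, see \cite{LR98,Ebe99}. Broken geodesic approximations are developed in \cite{AD99,CZ03}. The new points are the estimates (\ref{idea1}) and (\ref{idea2}), and the observation that a divergent Hessian bound suffices.

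In \S\ref{s2} we collect the standard ingredients, and in \S\ref{s3} we state the results. Short bridges are studied in \S\ref{s4}. In \S\ref{s5} we compute $L$ and $\bar L$. We prove (\ref{idea1}) in \S\ref{s6}, (\ref{idea2}) in \S\ref{s7}, and the main theorem in \S\ref{s8}.

\section{Preliminaries}\label{s2}

The curvature is $R(Y,Z)=[\nabla_Y,\nabla_Z]-\nabla_{[Y,Z]}$, and $\Ric Y=\sum_aR(Y,\epsilon_a)\epsilon_a$ for an orthonormal basis $(\epsilon_a)$. A subscript $u$ means that a tensor is read in the frame $u$. We write $\mathbb P^t_{y,z}$ for the bridge measure of duration $t$ from $y$ to $z$, with total mass $p_t(y,z)$. Time reversal maps it to $\mathbb P^t_{z,y}$, inverts the parallel translation, and changes the sign of Stratonovich line integrals. Constants implied by $\lesssim$ and $O$ depend only on $M$ and $\lambda$, unless stated otherwise.

\subsection{Variation of the parallel translation}

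Let $u_t$, $0\le t\le\tau$, be the horizontal lift of a Brownian motion $x_t$, and $B$ its anti-development. Let $\eta$ be a deterministic $C^1$ path in $\R^n$. When $x$ is varied in the direction $u_t\eta_t$, the frame $u_t$ moves horizontally over $u_t\eta_t$ and rotates by
\begin{equation}\label{rot}
q_t=\int_0^tR_{u_r}(\circ dB_r,\eta_r).
\end{equation}
This defines a derivation $D_\eta$ on smooth functions $\Phi$ of finitely many of the frames $u_r$. The integration by parts formula \cite{Bis84,Dri92,Lea93} is
\begin{equation}\label{ibp}
\E[D_\eta\Phi]=H_{\eta_0}(\E\Phi)+\E\Big[\Phi\int_0^\tau\<\dot\eta+\tfrac12\Ric_u\eta,dB\>\Big],
\end{equation}
where $H_{\eta_0}$ is the horizontal derivative in the initial frame. It is obtained by moving $u_0$ horizontally, replacing $B$ by $\int e^{-\varepsilon q}dB+\varepsilon\int(\dot\eta+\frac12\Ric_u\eta)dt$, and differentiating at $\varepsilon=0$ with the help of Girsanov's theorem.

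If $\eta_\tau=0$, then (\ref{ibp}) also holds with $\E$ replaced by integration against $\mathbb P^\tau_{x_0,z}$, cf.\ \cite{Dri94}. Indeed, integrate (\ref{ibp}) along a horizontal curve of initial frames and multiply $\Phi$ by functions of $x_\tau$. This gives the claim for almost every $z$. All terms are continuous in the end points, since by time reversal the last $\varepsilon$ units of time contribute $O(\sqrt\varepsilon)$ in every $L^p$, uniformly in $z$.

\subsection{The heat kernel near the diagonal}

Fix $r_0>0$ smaller than a quarter of the injectivity radius. For $d=d(y,z)\le r_0$ let $\bar P:T_yM\to T_zM$ be the parallel translation along the shortest geodesic, and put
\[
b=-\exp_z^{-1}y,\qquad s=1+d^2/\tau .
\]
We use \cite[Theorem 1.1]{Lud19}: for a Laplace type operator on $M$, the ratio of its heat kernel to the Euclidean Gaussian has an asymptotic expansion in powers of time, uniformly on $\{d\le r_0\}$ together with all spatial derivatives. For small $\tau$ it follows that
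\begin{equation}\label{ansatz}
p_\tau(y,z)=(2\pi\tau)^{-n/2}e^{-d^2/2\tau}J^{-1/2}e^{\tau A_\tau},\qquad \|A_\tau\|_{C^2}\lesssim1,
\end{equation}
where $J$ is the Jacobian determinant of the exponential map.

Let $P$ be the stochastic parallel translation along a bridge from $y$ to $z$. Its mean is the heat kernel of the connection Laplacian on $TM$, divided by $p_\tau$. The leading coefficient of that kernel is $J^{-1/2}\bar P$. On the diagonal its next coefficient is the scalar one times the identity \cite{BGV92}. Hence
\begin{equation}\label{meanP}
\E P=\bar P+O(\tau d+\tau^2).
\end{equation}
We also use the bound $p_t\le Ct^{-n/2}e^{-d^2/Ct}$, valid on all of $M\times M$ for $t\le1$ \cite{LY86}.

\begin{lemma}\label{geod}
For $Y=(Y_0,Y_1)\in T_yM\times T_zM$ put $Y^-=\bar PY_0$, $Y'=(Y_1-Y^-)/\tau$ and $|Y|=|Y_0|+|Y_1|$. Then:
\begin{enumerate}
\item[(a)] $\nabla_Y\bar P=\big(\bar R^0(Y^-)+\tau\bar R^1(Y')\big)\bar P$, where $\bar R^0=R(b,\cdot)+O(d^2)$ and $\bar R^1=\frac12R(b,\cdot)+O(d^2)$. In particular $|\nabla_Y\bar P|\lesssim d\,|Y|$.
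\item[(b)] $ds(Y)=2\<b,Y'\>$, and $-d\log p_\tau(Y)=\<b,Y'\>+O(\tau s)(|Y'|+|Y^-|)$.
\item[(c)] $-\nabla^2\log p_\tau(Y,Z)=\tau\<Y',Z'\>+O(s)|Y||Z|$.
\end{enumerate}
\end{lemma}

\begin{proof}
The Jacobi field with boundary values $Y$ differs from their linear interpolation by $O(d^2)|Y|$ in $C^1[0,1]$. Inserting it in the deterministic version of (\ref{rot}) gives (a). We also obtain $\nabla_Yb=\tau Y'+O(d^2)|Y|$. By the first variation formula, the derivative of $d^2/2$ along $Y$ is $\<b,Y_1-\bar PY_0\>$. Differentiating again, its Hessian is $\tau^2\<Y',Z'\>+O(d^2)|Y||Z|$. Finally $\log J$ is a smooth function of $(z,b)$ that vanishes to second order at $b=0$. Its derivative along $Y$ is therefore $O(\tau d)|Y'|+O(d^2)|Y|$. Now use (\ref{ansatz}).
\end{proof}

\subsection{Green kernels}

Write $Z_t=u_tz_t$, where the frame $u_t$ is parallel along the loop for $0\le t\le 1$. For a free loop define the holonomy $U\in O(n)$ by $u_1=u_0U$. Periodicity then reads $z_1=U^{-1}z_0$, and the reproducing kernel of (\ref{Hnorm}) is
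\[
G_U(r,t)=\frac1{2\lambda}\sum_{m\in\mathbb Z}e^{-\lambda|r-t-m|}U^{-m}.
\]
For a pinned loop we set $U=I$ and let $G_U$ be the Dirichlet Green function of $-\partial_t^2+\lambda^2$, times the identity. In both cases, on $[0,1]^2$,
\begin{equation}\label{green}
G_U(r,t)=-\tfrac12|r-t|I+E_U(r,t),\quad \|E_U\|_{C^2}\lesssim1,\quad\|E_U-E_{U'}\|_{C^2}\lesssim|U-U'|.
\end{equation}

\section{Main results}\label{s3}

\subsection{Geometric conditions}

Throughout, one of the following two conditions is in force.
\begin{enumerate}
\item[\underline{\bf C1}.] (Pinned loops.) Points $o,o'\in M$ and $\lambda\ge0$ are given. The measure $\mu$ is proportional to $\mathbb P^1_{o,o'}$, and tangent vectors satisfy $Z_0=0$, $Z_1=0$.
\item[\underline{\bf C2}.] (Free loops.) A number $\lambda>0$ is given. The measure $\mu$ is proportional to $\int_M\mathbb P^1_{y,y}\,dy$, and tangent vectors satisfy $Z_0=Z_1$.
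\end{enumerate}
Under \underline{\bf C2} both $\mu$ and $L$ are invariant under rotation of the loop. Bridges of other durations are covered by rescaling the metric. Let $\Cyl_d\subset\Cyl$ consist of the functions that involve only dyadic times.

\subsection{Statements}

\noindent{\bf Theorem \ref{main}.} {\it Assume \underline{\bf C1} or \underline{\bf C2}, and let $V\in L^2(\mu)$ be non-negative. Then $-L+V$ is essentially self-adjoint in $L^2(\mu)$ on $\Cyl_d$, and hence on $\Cyl$.}

\medskip
With $V=0$ this says that every $\xi\in L^2(\mu)$ for which $L\xi\in L^2(\mu)$ in the sense of distributions lies in the domain of the Friedrichs extension. In particular $\xi$ has a square integrable gradient. Unbounded potentials arise naturally on loop spaces, for instance in the logarithmic Sobolev inequality of \cite{GM98}.

\medskip
\noindent{\bf Corollary \ref{drift}.} {\it Let $\varphi\in C^\infty(M)$. The Ornstein--Uhlenbeck operator of the measure $\exp(\int_0^1\varphi(x_t)dt)\,\mu$ is essentially self-adjoint on $\Cyl$.}

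\medskip
By Girsanov's theorem, the choice $\varphi=-\frac12|\nabla h|^2-\frac12\Delta h$ gives the loop measures of the weighted Laplacian $\frac12\Delta+\nabla h$. We make no claim about cores in $L^p$ for $p>2$, or about non-compact $M$.

\section{Short Brownian bridges: moment estimates}\label{s4}

Consider the normalised bridge of small duration $\tau$ from $y$ to $z$, with $d(y,z)\le r_0$. We write $Z=\OO(\varepsilon)$ if $\|Z\|_{L^p}\le C_p\,\varepsilon$ for every $p<\infty$, with $C_p$ independent of $\tau,y,z$. By H\"older's inequality such bounds may be multiplied.

Let $S$ be one of the tensor valued one-forms $v\mapsto v$, $v\mapsto\Ric v$, $v\mapsto R(v,\cdot)$, denoted by $\mathrm{Id}$, $\Ric$, $R$. For $\phi\in C^1[0,\tau]$ let $\mathcal I(\phi,S)$ be the integral $\int_0^\tau\phi(t)S(\circ dx_t)$, with the integrand parallel translated along the bridge to $z$.

\begin{lemma}\label{bridge}
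We have
\[
\mathcal I(\phi,S)=\OO(\sqrt\tau\,s\|\phi\|_\infty),\qquad \mathcal I(1,S)=S_z(b)+\OO(\tau s),\qquad P=\bar P+\OO(\tau s).
\]
\end{lemma}

\begin{proof}
Extend $\exp^{-1}$ and $\bar P$ smoothly to $M\times M$ by a cut-off. First let $x$ be an unconditioned Brownian motion from $y$, and let $t\le\tau$. The Burkholder--Davis--Gundy inequality in $L^q$, $q\ge2$, holds with constant $C\sqrt q$. So the distance from $u_t$ to $u_0$ has $L^q$ norm at most $C\sqrt{q\tau}$, and $\int_0^t\phi S_u(\circ dB)$ has norm at most $C\sqrt{q\tau}\|\phi\|_\infty$. Apply It\^o's formula to
\[
\int_0^tS_u(\circ dB)-S_{u_0}(B_t),\qquad u_0^{-1}\exp_y^{-1}x_t-B_t,\qquad u_t^{-1}\bar P(y,x_t)u_0-I.
\]
Each is the sum of a term $O(t)$ and an It\^o integral whose integrand is a smooth function of the frame vanishing at $u_0$. Their $L^q$ norms are therefore at most $Cq\tau$.

On $[0,\tau/2]$ the bridge has the density $D=p_{\tau/2}(x_{\tau/2},z)/p_\tau(y,z)$ with respect to Brownian motion. By (\ref{ansatz}) and the Gaussian upper bound, $D\le e^{Cs}$. Since $\E D=1$, H\"older's inequality gives
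\[
\E[D|Z|^p]\le(\sup D)^{1/s}\big(\E|Z|^{ps}\big)^{1/s}\le e^C\|Z\|_{L^{ps}}^p .
\]
Taking $q=ps$, the above bounds hold on the first half of the bridge, with $\OO(\sqrt{\tau s})$ and $\OO(\tau s)$ in place of $\sqrt{q\tau}$ and $q\tau$. By time reversal they hold on the second half, seen from $z$.

It remains to join the halves at $w=x_{\tau/2}$. The largest distance $r$ between the points $y,w,z$ is $\OO(\sqrt{\tau s})$. By Taylor's formula,
\[
\bar P(w,z)\bar P(y,w)=\bar P(y,z)+O(r^2),\qquad \bar P(y,z)\exp_y^{-1}w-\exp_z^{-1}w=b+O(r^2),
\]
and the translate of $S_y$ differs from $S_z$ by $O(r)$. The three claims follow.
\end{proof}

\section{The operator along a partition}\label{s5}

Let $k$ be a large power of $2$, $\tau=1/k$ and $t_i=i\tau$. From now on $x_i$ stands for the node $x_{t_i}$. The free nodes form a point of $N=M^{k-1}$ under \underline{\bf C1}, and of $N=M^k$ under \underline{\bf C2}. Their law $\nu$ has density proportional to $\prod_{i=1}^kp_\tau(x_{i-1},x_i)$. Given the nodes, the $k$ segments are independent bridges, and $\OO$ will refer to this conditional law.

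We give $N$ the product metric, with Levi-Civita connection $\nabla$, and regard $C^\infty(N)$ as a subspace of $\Cyl_d$. A vector in the tangent space $T$ of $N$ is a sequence $Z=(Z_0,\dots,Z_k)$, with $Z_i\in T_{x_i}M$, that satisfies the boundary condition.

\subsection{Formulas for $L$ and $\bar L$}

Given isometries $P_i:T_{x_{i-1}}M\to T_{x_i}M$, which we call links, put $Z_i^-=P_iZ_{i-1}$, $Z_i'=(Z_i-Z_i^-)/\tau$ and
\[
Q_P(Y,Z)=a\tau\sum_{i=1}^k\<Y_i',Z_i'\>+c\tau\sum_{i=1}^k\<Y_i,Z_i\>,\qquad a=\frac{\lambda\tau}{\sinh\lambda\tau},\quad c=\frac{2\lambda}\tau\tanh\frac{\lambda\tau}2 .
\]
Let $\phi_+(t)=\sinh\lambda t/\sinh\lambda\tau$ and $\phi_-(t)=\phi_+(\tau-t)$. If $\lambda=0$, take $a=1$ and $\phi_+=t/\tau$.

Suppose that the links are the parallel translations along the segments of a loop. The extension of $Z$ with least $H$-norm equals $\phi_-Z_i^-+\phi_+Z_i$ on the $i$th segment, in a parallel frame, and $Q_P$ is the $H$-inner product of these extensions. Thus, for $F\in C^\infty(N)$, $\nabla^HF$ is the extension of the $Q_P$-gradient of $F$. Also, if $(e_\alpha)$ is a $Q_P$-orthonormal basis of $T$, then $\sum_\alpha e_{\alpha,i}\otimes e_{\alpha,j}=G_U(t_i,t_j)$ in a parallel frame. By (\ref{green}), the matrices
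\begin{equation}\label{cov}
\sum_\alpha e_{\alpha,i}\otimes e_{\alpha,j},\qquad \sum_\alpha e_{\alpha,i}\otimes e'_{\alpha,j},\qquad \sum_\alpha e'_{\alpha,i}\otimes e'_{\alpha,j}-\frac{\delta_{ij}}\tau I
\end{equation}
are bounded and Lipschitz in $U$, uniformly in $i,j,k$. In particular $\max_i|Z_i|^2\lesssim Q_P(Z,Z)$.

We use two sets of links. The stochastic links $P_i$ are the parallel translations along the random loop. The geodesic links $\bar P_i$ are defined on the open set $N_0$ where $d(x_{i-1},x_i)<r_0$ for all $i$. There $b_i$ and $s_i$ denote $b$ and $s$ for the $i$th segment. We write $\bar Q=Q_{\bar P}$ and $\|Z\|^2=\bar Q(Z,Z)$, and we let $\bar LF$ be the $\nu$-divergence of the $\bar Q$-gradient of $F$. For either set of links put
\[
\fa_i=-b_i+\sum_\alpha R(b_i,e^-_{\alpha,i})e^-_{\alpha,i},\qquad \fc_i=-\tfrac12\Ric b_i-\sum_\alpha R(b_i,e^-_{\alpha,i})e'_{\alpha,i}.
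\]

\begin{lemma}\label{formula}
The operator $L$ maps $\Cyl$ into $L^2(\mu)$. Let $F\in C^\infty(N)$, and let $X$ be its gradient for the stochastic links. On $N_0$,
\begin{equation}\label{normal}
LF=\sum_\alpha\nabla^2F(e_\alpha,e_\alpha)+\sum_i\big(\<\fa_i,X_i'\>+\<\fc_i,X_i^-\>\big)+\sum_i\OO(\tau s_i)\big(|X_i'|+|X_i^-|\big).
\end{equation}
The same formula holds for $\bar LF$ when the geodesic links are used throughout.
\end{lemma}

\begin{proof}
First let $Z$ have just one non-zero component, $Z_j=A(x_j)$, where $A$ is a vector field on $M$. Its extension lives on the two segments adjacent to $x_j$. View both as bridges that start at $x_j$, one of them in reversed time. Apply (\ref{ibp}) to each, and integrate over $x_j$ using the divergence theorem on $M$. By the Leibniz rule and linearity we obtain, for every $Z$ that is a smooth function of the nodes and links,
\begin{equation}\label{div}
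\int Z\Phi\,d\mu=-\int\Phi\Big(\tr\nabla Z-\sum_i\delta_i(Z)\Big)d\mu,\qquad\Phi\in\Cyl .
\end{equation}
Here $\nabla_WZ$ is the covariant derivative along the extension of $W\in T$. By (\ref{rot}) the links vary by $\nabla_WP_i=q_i(W)P_i$, where
\[
q_i(W)=R_i^0(W_i^-)+\tau R_i^1(W_i'),\qquad R_i^0=\mathcal I_i(\phi_-+\phi_+,R),\quad R^1_i=\mathcal I_i(\phi_+,R),
\]
and $\mathcal I_i$ refers to the $i$th segment. The forward and backward It\^o integrals in (\ref{ibp}), put in Stratonovich form, give
\begin{align*}
\delta_i(Z)={}&\big\<\mathcal I_i(\dot\phi_-,\mathrm{Id})+\tfrac12\mathcal I_i(\phi_-,\Ric),Z_i^-\big\>\\
&+\big\<\mathcal I_i(\dot\phi_+,\mathrm{Id})-\tfrac12\mathcal I_i(\phi_+,\Ric),Z_i\big\>+O(\tau)(|Z_i^-|+|Z_i|).
\end{align*}

Differentiating $Q_P(X,\cdot)=dF$ gives $Q_P(\nabla_WX,Z)=\nabla^2F(W,Z)-(\nabla_WQ_P)(X,Z)$, where
\begin{equation}\label{dQ}
(\nabla_WQ_P)(Y,Z)=-a\sum_i\big(\<q_i(W)Y_i^-,Z_i'\>+\<Y_i',q_i(W)Z_i^-\>\big).
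\end{equation}
Taking $Z=X$ in (\ref{div}), we find
\begin{equation}\label{exact}
LF=\sum_\alpha\nabla^2F(e_\alpha,e_\alpha)-\sum_\alpha(\nabla_{e_\alpha}Q_P)(X,e_\alpha)-\sum_i\delta_i(X).
\end{equation}
For a fixed partition all these terms have finite moments, since each half of a bridge has a bounded density with respect to Brownian motion. This part of the argument does not need equal spacing, so $L\,\Cyl\subset L^2(\mu)$.

Now work on $N_0$, and ignore terms of the size of the remainder in (\ref{normal}). The quantities $a$, $\phi_-+\phi_+$ and $\tau\dot\phi_+$ are $1+O(\tau^2)$, and $\dot\phi_-+\dot\phi_+=O(\tau)$. By Lemma \ref{bridge}, $R_i^0=R(b_i,\cdot)+\OO(\tau s_i)$ and $R_i^1=\OO(\sqrt\tau s_i)$. By (\ref{cov}), the part $R_i^0$ contributes to (\ref{exact}) the two sums over $\alpha$ in $\fa_i$ and $\fc_i$. The part $\tau R_i^1$ contributes only through the singular term $I/\tau$ in (\ref{cov}), and gives
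\[
\sum_a\<R_i^1(\epsilon_a)X_i^-,\epsilon_a\>=-\<\mathcal I_i(\phi_+,\Ric),X_i^-\>.
\]
Since $X_i=X_i^-+\tau X_i'$, the term $-\delta_i(X)$ gives
\[
-\<b_i,X_i'\>-\tfrac12\<\mathcal I_i(\phi_--\phi_+,\Ric),X_i^-\>.
\]
The two Ricci integrals add up to $-\frac12\mathcal I_i(\phi_-+\phi_+,\Ric)=-\frac12\Ric b_i+\OO(\tau s_i)$. This proves (\ref{normal}).

For $\bar L$, formula (\ref{exact}) holds with $\bar R^0,\bar R^1$ in place of $R^0,R^1$ and with $\delta_i=-d\log p_\tau(x_{i-1},x_i)$. By Lemma \ref{geod}, $\bar R^0$ gives the same sums as before, $\tau\bar R^1$ gives $-\frac12\<\Ric b_i,X_i^-\>$, and $-\delta_i$ gives $-\<b_i,X_i'\>$.
\end{proof}

\subsection{Basic estimates}

On $N_0$ choose a frame $\bar u_0$ at $x_0$ and put $\bar u_i=\bar P_i\bar u_{i-1}$. Let $\zeta_j$ be the sum over $1\le i\le j$ of the pairs $(b_i,R(b_i,\cdot))$, each read in the frame $\bar u_i$. The norm $|\zeta_j|$ does not depend on the choice of $\bar u_0$. For a constant $C_0$ define
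\[
\Theta=\frac{\tau}{C_0}\sum_{i=1}^ks_i^8+k^{-2}\sum_{j=1}^k|\zeta_j|^8\quad\text{on }N_0,\qquad\Theta=\infty\quad\text{elsewhere}.
\]
We call a quantity \emph{negligible} if it is $O(k^{-m})$ for every $m$.

\begin{lemma}\label{good}
If $C_0$ is large enough, then $\nu(\Theta\ge1)$ is negligible.
\end{lemma}

\begin{proof}
Let $\nu_0$ be the law of the Markov chain $(x_0,\dots,x_{k-1})$ with transition density $p_\tau$, started at $o$ or from the normalised volume. On these coordinates $\nu\lesssim k^{n/2}\nu_0$, so an event negligible for $\nu_0$ is negligible for $\nu$. Where $d(x_{i-1},x_i)\ge r_0$, put $b_i=0$ and choose the link measurably.

Under $\nu_0$ the Gaussian bound shows that each such long step has probability at most $Ce^{-k/C}$. It also shows that all moments of $s_i$, conditioned on the past, are bounded. The conditional mean of $\exp_{x_{i-1}}^{-1}x_i$ is $O(\tau)$, as one sees by applying $\frac12\Delta$ to a cut-off of this function. Since $R_{\bar u_i}=R_{\bar u_{i-1}}+O(|b_i|)$, the increments of $\zeta$ have conditional mean $O(\tau)$ and $L^p$ norm $O(\sqrt\tau)$. By Burkholder's inequality, $\zeta_j$ is bounded in every $L^p$ for $j<k$. In the same way $\tau\sum_{i<k}s_i^8$ is at most a fixed constant plus a martingale of $L^p$ norm $O(\sqrt\tau)$.

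For the last segment, the law of $(x_{k-1},x_k)$ under $\nu$ has density at most $Cp_\tau(x_{k-1},x_k)$ in the free variables. So $s_k$ has bounded moments, and a long last step is negligible. Markov's inequality with large $p$ completes the proof.
\end{proof}

Fix such a $C_0$ and put $\G=\{\Theta\le5\}$. On $\G$,
\begin{equation}\label{onG}
\tau\sum_is_i^8\lesssim1,\qquad\max_is_i\lesssim k^{1/8},\qquad\sum_i|b_i|\lesssim\sqrt k,\qquad\max_j|\zeta_j|\lesssim k^{1/4}.
\end{equation}
For large $k$ the set $\G$ is therefore compact in $N_0$. The first two derivatives of $\Theta$ on $\G$ are bounded by a fixed power of $k$.

Finally we define the weighted Hessian norm. With the geodesic links, let
\[
Q^w(Y,Z)=a\tau\sum_is_i^2\<Y_i',Z_i'\>+c\tau\sum_i\<Y_i,Z_i\>.
\]
Define $\bar Q$-symmetric operators $\W$ and $\K$ on $T$ by $\bar Q(\W Y,Z)=Q^w(Y,Z)$ and $\bar Q(\K Y,Z)=\nabla^2F(Y,Z)$. Then $1\le\W\lesssim k^{1/4}$ on $\G$. Put
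\[
\sigma(F)^2=\tr(\K\W\K)\ge\|\K\|_{HS}^2 .
\]
All Hilbert--Schmidt norms on $T$ refer to $\bar Q$.

\section{Stochastic and geodesic parallel translations}\label{s6}

In this section the nodes are fixed in $\G$, and $\E$ is the conditional expectation. From here on, $X$ denotes the $\bar Q$-gradient of a function $F\in C^\infty(N)$, and $X^P$ its $Q_P$-gradient.

Let $u_i=P_i\cdots P_1\bar u_0$ and $g_i=\bar u_i^{-1}u_i\in O(n)$. Let $U$ and $\bar U$ be the two holonomies. For sequences of vectors or matrices, a prime denotes the backward difference divided by $\tau$. A vector of $T$ with components $z$ in the frames $u$ has components $gz$ in the frames $\bar u$, and
\begin{equation}\label{leib}
(gz)_i'=g_iz_i'+g_i'z_{i-1}.
\end{equation}

\begin{lemma}\label{gauge}
There are independent centred random matrices $m_i=\OO(\tau s_i)$ such that
\[
g_i=I+\OO(\sqrt\tau),\qquad U=\bar U+\OO(\sqrt\tau),\qquad g_i'=m_i/\tau+\OO(\sqrt\tau s_i).
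\]
Moreover $Q_P(X^P,X^P)^{1/2}=\OO(\|X\|)$.
\end{lemma}

\begin{proof}
We have $g_i=\rho_ig_{i-1}$, where the matrices $\rho_i=\bar u_i^{-1}P_i\bar u_{i-1}$ are independent. By Lemma \ref{bridge} and (\ref{meanP}), $\rho_i=I+\OO(\tau s_i)$ and $\E\rho_i=I+O(\tau^{3/2}s_i)$. With $m_i=\rho_i-\E\rho_i$ this gives
\[
g_i-g_{i-1}=m_ig_{i-1}+O(\tau^{3/2}s_i).
\]
Burkholder's inequality and (\ref{onG}) yield $g_i=I+\OO(\sqrt\tau)$, and the expansion of $g_i'$ follows. Under \underline{\bf C2} we have $U=\bar Ug_k$, while under \underline{\bf C1} both holonomies are $I$ by convention.

By (\ref{leib}), every $Z\in T$ satisfies
\[
\|Z\|\lesssim\Big(1+\tau\sum_i|g_i'|^2\Big)^{1/2}Q_P(Z,Z)^{1/2}.
\]
The first factor is $\OO(1)$, and the last claim follows by duality.
\end{proof}

\begin{lemma}\label{first}
Let $Y\in T$ be random, with components $y$ in the frames $u$. Let $\bar Y\in T$ be deterministic, with components $\bar y$ in the frames $\bar u$. If $y_i-\bar y_i=\OO(\varepsilon)$ and $g_iy_i'-\bar y_i'=\OO(\varepsilon)$ for all $i$, then
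\[
\big(\E\,|dF(Y)-dF(\bar Y)|^2\big)^{1/2}\lesssim\big(\varepsilon+k^{-3/8}\max_i|\bar y_i|\big)\|X\|.
\]
\end{lemma}

\begin{proof}
Read $X$ in the frames $\bar u$. By (\ref{leib}), $dF(Y-\bar Y)=\bar Q(X,Y-\bar Y)$ equals
\[
a\tau\sum_i\big\<X_i',\,g_iy_i'-\bar y_i'+g_i'(y_{i-1}-\bar y_{i-1})+g_i'\bar y_{i-1}\big\>+c\tau\sum_i\<X_i,g_iy_i-\bar y_i\>.
\]
By Lemma \ref{gauge}, (\ref{onG}) and the Cauchy--Schwarz inequality, this is
\[
a\sum_i\<X_i',m_i\bar y_{i-1}\>+\OO\big((\varepsilon+\sqrt\tau\max|\bar y_i|)\|X\|\big).
\]
The remaining sum has independent centred terms. Its variance is at most
$C\sum_i\tau^2s_i^2|X_i'|^2\max|\bar y_i|^2\lesssim k^{-3/4}\|X\|^2\max|\bar y_i|^2$.
\end{proof}

\begin{proposition}\label{compare}
On $\G$, for every $F\in C^\infty(N)$,
\[
\E\,(LF-\bar LF)^2\lesssim\tau\,\sigma(F)^2+\|X\|^2 .
\]
\end{proposition}

\begin{proof}
We compare the two versions of (\ref{normal}). Their remainders are $\OO(\|X\|)$, by the Cauchy--Schwarz inequality, (\ref{onG}) and the last claim of Lemma \ref{gauge}.

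\emph{First order terms.} By (\ref{cov}) and Lemma \ref{gauge}, the two versions of $\fa_i$ differ by $\OO(\sqrt\tau|b_i|)=\OO(\tau s_i)$, and so do those of $\fc_i$. At the cost of another remainder $\OO(\|X\|)$ we may use the geodesic coefficients in both formulas. We read them in the frames $\bar u$.

The first order terms are then $dF(Y)$ and $dF(\bar Y)$, where $Y$ has the $u$-components
\[
y_j=\sum_i\Big[\Big(\sum_\alpha e_{\alpha,j}\otimes e'_{\alpha,i}\Big)g_i^T\fa_i+\Big(\sum_\alpha e_{\alpha,j}\otimes e_{\alpha,i-1}\Big)g_i^T\fc_i\Big].
\]
The $\bar u$-components $\bar y$ of $\bar Y$ are given by the same formula with $\bar U$ in place of $U$ and $g=I$. The singular term of (\ref{cov}) contributes $g_j^T\fa_j/\tau$ to $y_j'$, and this cancels in $g_jy_j'-\bar y_j'$. All other coefficients change by $\OO(\sqrt\tau)$, while $\sum_i(|\fa_i|+|\fc_i|)\lesssim\sqrt k$. So Lemma \ref{first} applies with $\varepsilon=1$.

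Next, $\bar y_j=\sum_i\Gamma_{ji}(\zeta_i-\zeta_{i-1})$ for linear maps $\Gamma_{ji}$ built from $G_{\bar U}$ and its first differences. By (\ref{green}) these maps are bounded and have bounded total variation in $i$. Summation by parts and (\ref{onG}) give $\max|\bar y_j|\lesssim k^{1/4}$. The first order terms therefore differ by $O(\|X\|)$ in $L^2$.

\emph{Coordinates for the Hessian.} Let $\hat T$ be the space of all sequences $v=(v_0,\dots,v_k)$ in $\R^n$, with squared norm $\sum_{i=0}^k\tau_i|v_i'|^2$. Here $v_0'=v_0$, $\tau_0=1$, and $\tau_i=\tau$ for $i\ge1$. We also put $s_0=1$ and $g_0'=m_0=0$. The frames $\bar u$ identify $T$ with a subspace of $\hat T$. A uniformly bounded projection onto it is
\[
(\Pi v)_i=v_i-(1-t_i)v_0-t_iv_k\qquad\text{or}\qquad(\Pi v)_i=v_i+t_i(\bar U^{-1}v_0-v_k),
\]
under \underline{\bf C1} and \underline{\bf C2} respectively. Define matrices $S_{ij}=S_{ji}^T$ by
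\[
\nabla^2F(\Pi v,\Pi z)=\sum_{i,j=0}^k\tau_i\tau_j\<v_i',S_{ij}z_j'\>.
\]
For $Z\in T$ we have $\bar Q(\Pi v,Z)=\sum_i\tau_i\<v_i',\kappa_i\>$, with $\kappa_0=O(\|Z\|)$ and $\kappa_i=aZ_i'+O(\|Z\|)$ for $i\ge 1$. Hence $\sum_i\tau_is_i^2|\kappa_i|^2\lesssim Q^w(Z,Z)$. Take $Z=\K\Pi z$ and sum over an orthonormal basis of vectors $z\in\hat T$. This gives
\begin{equation}\label{Sbound}
\sum_{i,j}\tau_i\tau_js_i^2|S_{ij}|^2\lesssim\sigma^2,\qquad\sigma=\sigma(F).
\end{equation}

\emph{Second order terms.} Read the $Q_P$-orthonormal basis in the frames $u$, and put
\[
C^{11}_{ij}=\sum_\alpha e'_{\alpha,i}\otimes e'_{\alpha,j},\quad C^{01}_{ij}=(C^{10}_{ji})^T=\sum_\alpha e_{\alpha,i-1}\otimes e'_{\alpha,j},\quad C^{00}_{ij}=\sum_\alpha e_{\alpha,i-1}\otimes e_{\alpha,j-1},
\]
with $e_{\alpha,-1}=0$. Bars denote the same matrices for the geodesic links. By (\ref{leib}), the second order terms differ by $\sum_{i,j}\tau_i\tau_j\<S_{ij},D_{ij}\>$, where
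\[
D_{ij}=g_iC^{11}_{ij}g_j^T-\bar C^{11}_{ij}+g_i'C^{01}_{ij}g_j^T+g_iC^{10}_{ij}g_j'^T+g_i'C^{00}_{ij}g_j'^T .
\]
The singular part $\delta_{ij}I/\tau$ of $C^{11}_{ij}$, present for $i\ge1$, cancels because $g_i$ is orthogonal. By (\ref{cov}) and Lemma \ref{gauge},
\[
D_{ij}=\tau^{-1}m_i\bar C^{01}_{ij}+\tau^{-1}\bar C^{10}_{ij}m_j^T+\tau^{-2}m_i\bar C^{00}_{ij}m_j^T+\OO(\sqrt\tau s_is_j).
\]
We estimate the contributions in turn, using (\ref{onG}) and (\ref{Sbound}).

The last term contributes $\OO\big(\sqrt\tau\sum\tau_i\tau_js_is_j|S_{ij}|\big)=\OO(\sqrt\tau\sigma)$.

Each of the two linear terms gives a sum of independent centred variables. Its variance is at most
\[
C\sum_{i\ge1}\tau^2s_i^2\Big(\sum_j\tau_j|S_{ij}|\Big)^2\lesssim\tau\sigma^2 .
\]

In the quadratic term, the summands belonging to distinct pairs $\{i,j\}$ with $i\ne j$ are orthogonal. Their total variance is at most $C\sum\tau^4s_i^2s_j^2|S_{ij}|^2\lesssim\tau^2k^{1/4}\sigma^2$. The diagonal contributes $\OO\big(\sum_i\tau^2s_i^2|S_{ii}|\big)=\OO(\sqrt\tau\sigma)$.

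The second order terms therefore differ by $O(\sqrt\tau\sigma)$ in $L^2$.
\end{proof}

\section{Hessian estimates}\label{s7}

This section concerns only the geodesic links. We first estimate the terms produced by differentiating them.

\begin{lemma}\label{christoffel}
On $\G$, for $X\in T$, each of the following bilinear forms in $(W,Z)$ has Hilbert--Schmidt norm at most $C\sqrt k\|X\|$:
\[
(\nabla_{\W W}\bar Q)(X,Z),\qquad(\nabla_W\bar Q)(X,\W Z),\qquad(\nabla_W\bar Q)(\W X,Z),\qquad(\nabla_WQ^w)(X,Z).
\]
\end{lemma}

\begin{proof}
Call a linear map $T\to T_{x_i}M$ \emph{bounded} if its operator norm is $O(1)$. Its Hilbert--Schmidt norm is then also $O(1)$, as the target has dimension $n$. We have $\W Z=\sum_\alpha Q^w(Z,e_\alpha)e_\alpha$ and $\tau\sum_j s_j^2|Z_j'|\lesssim\|Z\|$. So by (\ref{cov}) the maps
\begin{equation}\label{bounded}
Z\mapsto Z_i,\qquad Z\mapsto(\W Z)_i,\qquad Z\mapsto(\W Z)_i'-as_i^2Z_i'
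\end{equation}
are bounded.

The derivative $\nabla\bar Q$ is given by (\ref{dQ}), where now $|q_i(W)|\lesssim|b_i|(|W_{i-1}|+|W_i|)$ by Lemma \ref{geod}(a). The derivative $\nabla Q^w$ is given by the same sum with the extra factors $s_i^2$, plus the term
\begin{equation}\label{third}
4a\tau\sum_is_i\<b_i,W_i'\>\<X_i',Z_i'\>,
\end{equation}
which comes from Lemma \ref{geod}(b). Apart from (\ref{third}), each of the four forms is a sum of finitely many forms of the following two kinds.

The first kind is $\sum_iB_i(W,Z)$, where $B_i$ is a bilinear function of a bounded map of $W$ and a bounded map of $Z$, with coefficients $O\big(|b_i|(s_i^2|X_i'|+\|X\|)\big)$. Its Hilbert--Schmidt norm is at most
\[
C\sum_i|b_i|\big(s_i^2|X_i'|+\|X\|\big)\lesssim\Big(\sum_is_i^5\Big)^{1/2}\|X\|+\sqrt k\|X\|\lesssim\sqrt k\|X\|.
\]

The second kind is $\sum_i\<B_i(W),Z_i'\>$, where $B_i$ has norm $O(|b_i|s_i^2\|X\|)$. Since $\tau\sum|Z_i'|^2\lesssim\|Z\|^2$, its squared Hilbert--Schmidt norm is at most
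\[
C\tau^{-1}\sum_i|b_i|^2s_i^4\|X\|^2\lesssim k\|X\|^2 .
\]

Finally, (\ref{third}) has squared norm at most $C\sum_is_i^2|b_i|^2|X_i'|^2\lesssim k^{3/8}\|X\|^2$.
\end{proof}

Choose a smooth Riemannian metric on $N$ that equals $\bar Q$ near $\G$. We use it, together with $\nu$, to define $\|\cdot\|$, the gradient and $\bar L$ on all of $N$. Fix $f\in\Cyl_d$. For large $k$ we have $f\in C^\infty(N)$. Let $F\in C^\infty(N)$ solve
\begin{equation}\label{resolvent}
F-\bar LF=f,
\end{equation}
and let $X$ be its gradient. From now on constants may depend on $f$. The maximum principle and an integration by parts give
\begin{equation}\label{apriori}
|F|\le\|f\|_\infty,\qquad|\bar LF|\le2\|f\|_\infty,\qquad\int\|X\|^2d\nu\le\|f\|_\infty^2 .
\end{equation}
Let $\chi=\theta(\Theta)$, where $\theta$ is a fixed smooth function with values in $[0,1]$, equal to $1$ on $[0,2]$ and to $0$ on $[3,\infty]$. The derivatives of $\chi$ vanish outside $\mathcal S=\{2\le\Theta\le3\}$.

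\begin{proposition}\label{hessian}
The integral $\int_{\mathcal S}\|X\|^2d\nu$ is negligible, and
\[
\int\chi^2\sigma(F)^2\,d\nu\lesssim k .
\]
\end{proposition}

\begin{proof}
Let $\psi$ be a fixed smooth function of $\Theta$ that equals $1$ on $\mathcal S$ and vanishes unless $1<\Theta<4$. Testing $\bar LF$ against $\psi^2F$ and using (\ref{apriori}) gives
\[
\int\psi^2\|X\|^2d\nu\lesssim\int\big(\psi^2+\|\operatorname{grad}\psi\|^2\big)d\nu\lesssim k^C\nu(\Theta\ge1).
\]
By Lemma \ref{good} this is negligible.

Put $\Psi=-\sum_i\log p_\tau(x_{i-1},x_i)$. For smooth vector fields $X,Z$ on $N$, the weighted Bochner identity for the product metric is
\begin{equation}\label{bochner}
\int\dv_\nu X\,\dv_\nu Z\,d\nu=\int\Big(\tr(\nabla X\circ\nabla Z)+(\Ric_N+\nabla^2\Psi)(X,Z)\Big)d\nu .
\end{equation}
The trace of an endomorphism does not depend on a metric, so we may estimate it using $\bar Q$. We take $Z=\chi^2Y$, where $Y=\W X$.

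Let $X_f$ be the gradient of $f$. By (\ref{cov}), $\|X_f\|\lesssim1$ on $\G$. Since $\dv_\nu X=F-f$, the left hand side of (\ref{bochner}) is
\[
\int\chi^2Q^w(X_f-X,X)\,d\nu\le\frac14\int\chi^2Q^w(X_f,X_f)\,d\nu\lesssim k^{1/4}.
\]

By (\ref{bounded}), $\max|X_i|+\max|Y_i|\lesssim\|X\|$. Lemma \ref{geod}(c) therefore gives
\begin{equation}\label{curv}
|(\Ric_N+\nabla^2\Psi)(X,Y)|\lesssim\|X\|\|Y\|+\|X\|^2\sum_is_i\lesssim k\|X\|^2 .
\end{equation}
This is where the Gaussian form of the Hessian matters. The usual bound $|\nabla^2\log p_\tau|\lesssim s/\tau$ would give $k^2$ here.

Differentiating $\bar Q(X,\cdot)=dF$ and $\bar Q(Y,\cdot)=Q^w(X,\cdot)$, we obtain
\[
\nabla X=\K+\Xi,\qquad\nabla Y=\W(\K+\Xi)+\Xi_1,
\]
where $\bar Q(\Xi W,\cdot)=-(\nabla_W\bar Q)(X,\cdot)$ and $\bar Q(\Xi_1W,\cdot)=(\nabla_WQ^w)(X,\cdot)-(\nabla_W\bar Q)(Y,\cdot)$. By Lemma \ref{christoffel}, the operators $\W\Xi$, $\Xi\W$ and $\Xi_1$ have Hilbert--Schmidt norm $O(\sqrt k\|X\|)$. So does $\Xi$, since $\W\ge1$. With $\sigma=\sigma(F)\ge\|\K\|_{HS}$ it follows that
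\begin{align*}
\tr(\nabla X\circ\nabla Y)&=\sigma^2+\tr(\K\W\Xi)+\tr(\Xi\W\K)+\tr(\Xi\W\Xi)+\tr\big((\K+\Xi)\Xi_1\big)\\
&\ge\tfrac12\sigma^2-Ck\|X\|^2 .
\end{align*}

The cut-off adds the term $2\chi\,d\chi(\nabla_YX)$ to the trace in (\ref{bochner}). Its absolute value is at most
\[
k^C1_{\mathcal S}\,\chi\,\big(\sigma+\sqrt k\|X\|\big)\|X\|\le\tfrac14\chi^2\sigma^2+k^{C'}1_{\mathcal S}\|X\|^2 .
\]
Collecting terms,
\[
\int\chi^2\sigma^2d\nu\lesssim k^{1/4}+k\int\|X\|^2d\nu+k^{C'}\int_{\mathcal S}\|X\|^2d\nu\lesssim k.\qedhere
\]
\end{proof}

\section{Essential self-adjointness}\label{s8}

\begin{lemma}\label{approx}
For every $f\in\Cyl_d$ there are $F_m\in\Cyl_d$ with $|F_m|\le\|f\|_\infty$ such that $(1-L)F_m\to f$ in $L^2(\mu)$.
\end{lemma}

\begin{proof}
Let $F$ solve (\ref{resolvent}). We claim that $(1-L)(\chi F)\to f$ weakly in $L^2(\mu)$ as $k\to\infty$. Since $|\chi F|\le\|f\|_\infty$, Mazur's lemma then provides convex combinations with the required properties.

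We first prove boundedness. We have
\[
L(\chi F)=\chi LF+FL\chi+2\<\nabla^H\chi,\nabla^HF\>_H .
\]
By Propositions \ref{compare} and \ref{hessian} and by (\ref{apriori}),
\[
\int\chi^2(LF)^2d\mu\lesssim\int\chi^2\big((\bar LF)^2+\tau\sigma(F)^2+\|X\|^2\big)d\nu\lesssim1 .
\]
The other two terms vanish outside $\mathcal S$. On $\mathcal S$, Lemma \ref{formula} and Proposition \ref{compare}, applied to $\chi$, bound the conditional second moment of $L\chi$ by a power of $k$. By Lemma \ref{gauge}, the conditional second moment of $\<\nabla^H\chi,\nabla^HF\>_H$ is at most $k^C\|X\|^2$. Both terms are thus negligible in $L^2(\mu)$, by Lemma \ref{good} and Proposition \ref{hessian}.

It remains to test against a fixed $\Phi\in\Cyl_d$, since these functions are dense in $L^2(\mu)$. Take $k$ so large that $\Phi\in C^\infty(N)$. Let $Y$ and $\bar Y$ be the gradients of $\Phi$ for $Q_P$ and $\bar Q$. Terms containing $d\chi$ are negligible as before. Up to such terms, (\ref{defL}) and (\ref{resolvent}) give
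\begin{align*}
\int\Phi\,(1-L)(\chi F)\,d\mu&=\int\chi\big(\Phi F+dF(Y)\big)d\mu,\\
\int\chi\Phi f\,d\nu&=\int\chi\big(\Phi F+dF(\bar Y)\big)d\nu .
\end{align*}
Let $\omega_l$ be the partial gradient of $\Phi$ at $x_l$, read in the frame $\bar u_l$. These vectors are bounded, and only a fixed number of them are non-zero. The components of $Y$ and $\bar Y$ are
\[
y_i=\sum_lG_U(t_i,t_l)g_l^T\omega_l,\qquad\bar y_i=\sum_lG_{\bar U}(t_i,t_l)\omega_l .
\]
By (\ref{green}) and Lemma \ref{gauge}, Lemma \ref{first} applies with $\varepsilon=C_\Phi\sqrt\tau$ and $\max|\bar y_i|\le C_\Phi$. The two right hand sides therefore differ by at most $C_\Phi k^{-3/8}$. Since $\int\chi\Phi f\,d\nu\to\int\Phi f\,d\mu$, the claim follows.
\end{proof}

\begin{theorem}\label{main}
Assume \underline{\bf C1} or \underline{\bf C2}, and let $V\in L^2(\mu)$ be non-negative. Then $-L+V$ is essentially self-adjoint in $L^2(\mu)$ on $\Cyl_d$, and hence on $\Cyl$.
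\end{theorem}

\begin{proof}
The operator is symmetric and non-negative, so it suffices to show that $(1-L+V)\Cyl_d$ is dense. For $V=0$ this is Lemma \ref{approx}. For general $V$ we use a semigroup form of Kato's argument \cite{Kat72}.

Let $\mathbf L$ be the Friedrichs extension of $L$. It is the generator of a Dirichlet form, so $e^{t\mathbf L}$ and $\mathbf R=(1-\mathbf L)^{-1}$ extend to contractions of $L^1(\mu)$. Suppose that $\xi\in L^2(\mu)$ is orthogonal to $(1-L+V)\Cyl_d$. Given $f\in\Cyl_d$, take $F_m$ from Lemma \ref{approx}. Then $F_m\to\mathbf Rf$ in $L^2$. The $F_m$ are uniformly bounded, so also $VF_m\to V\mathbf Rf$ in $L^2$. Hence
\[
\int\xi f\,d\mu=-\int V\xi\,\mathbf Rf\,d\mu=-\int\mathbf R(V\xi)\,f\,d\mu .
\]
The algebra $\Cyl_d$ generates the $\sigma$-field, so $\xi=-\mathbf R(V\xi)$. Thus $\xi$ lies in the domain of the $L^1$ generator, and $(1-\mathbf L)\xi=-V\xi$. Since $e^{t\mathbf L}$ contracts $L^1$, we have $\int\operatorname{sgn}(\xi)\,\mathbf L\xi\,d\mu\le0$. It follows that
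\[
\int|\xi|\,d\mu\le-\int V|\xi|\,d\mu\le0,
\]
and $\xi=0$.
\end{proof}

\begin{corollary}\label{drift}
Let $\varphi\in C^\infty(M)$ and $A=\int_0^1\varphi(x_t)\,dt$. The Ornstein--Uhlenbeck operator of the measure $e^A\mu$ is essentially self-adjoint on $\Cyl$.
\end{corollary}

\begin{proof}
Approximation by Riemann sums shows that $A$ is a bounded element of the form domain, with bounded gradient. The forms of $\mu$ and $e^A\mu$ therefore have the same domain, and multiplication by $e^{\pm A}$ preserves it. Replacing the test function $\Phi$ by $e^{-A}\Phi$, we see that the generator for $e^A\mu$ has the same domain as $\mathbf L$, and equals $\mathbf L+\<\nabla^HA,\nabla^H\cdot\>_H$. By the closed graph theorem the two graph norms are equivalent. Since $\Cyl$ is a core for $\mathbf L$ by Theorem \ref{main}, it is a core for both.
\end{proof}

\subsection*{Summary}

Under \underline{\bf C1} or \underline{\bf C2}, replacing stochastic by geodesic parallel translation on a partition of mesh $1/k$ changes the Ornstein--Uhlenbeck operator by $k^{-1/2}$ times a weighted Hessian, plus a bounded multiple of the gradient. For the finite dimensional resolvent this Hessian is $O(k^{1/2})$ in $L^2$. Consequently the smooth cylindrical functions form a core for $-L+V$, for every non-negative $V\in L^2(\mu)$, on the pinned and free loop spaces of every compact Riemannian manifold.

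\end{document}
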